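\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\LCS}{LCS}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}}

\title{Codes correcting a $0.4512$ fraction of adversarial bit-deletions\\ carry only $\mathrm{poly}(\log\log N)$ bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a binary code $C\subset\{0,1\}^N$ correcting $0.4512N$ adversarial deletions has size at most $2^{\mathrm{poly}(\log\log N)}$. Guruswami, He and Li obtained the bound $2^{\mathrm{poly}(\log N)}$ for a deletion fraction $\frac12-10^{-40}$, and Hamai recently obtained $2^{o(N)}$ at the zero-rate threshold $\sqrt2-1$. We also prove that, for every deletion fraction above $\sqrt2-1$, a code has only $\mathrm{poly}(\log N)$ codewords in which all substrings are balanced to within $N/\mathrm{poly}(\log N)$. For such codewords the range of deletion fractions is sharp, and the bound is sharp up to the degree of the polynomial.

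The main new tool is an area argument in the plane of pairs of positions. It lets us match two strings whose oscillation scales are known to agree only on a bounded number of intervals.
\end{abstract}

\section{Introduction}

An adversary who deletes $pN$ of the $N$ bits of a codeword can confuse two codewords exactly when they have a common subsequence of length $(1-p)N$. Write $\LCS(x,y)$ for the length of a longest common subsequence of $x$ and $y$. A set $C\subset\{0,1\}^N$ is a \emph{$p$-deletion correcting code} if $\LCS(x,y)<(1-p)N$ for all distinct $x,y\in C$.

Such codes can have positive rate when $p<\sqrt2-1$, by a construction of Bukh, Guruswami and H\aa stad~\cite{BGH}. They cannot when $p\ge\sqrt2-1$, by a recent theorem of Hamai~\cite{Hamai}. For $p\ge\frac12$ they have at most two codewords. This leaves the analogue of the Plotkin range:
\begin{quote}
\emph{How large can a $p$-deletion correcting code be when $\sqrt2-1<p<\frac12$?}
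\end{quote}
Throughout this range there are codes of size $\Omega_p(\log N)$, carrying about $\log\log N$ bits~\cite{BM}. Guruswami, He and Li~\cite{GHL} proved the upper bound $2^{(\log N)^A}$ for $p=\frac12-10^{-40}$, with $A$ an absolute constant, and conjectured that the truth there is $O(\log N)$. Measured in bits, their upper bound is exponentially far from the lower bound.

\subsection{Our results}

We reduce this exponential gap to a polynomial one on more than half of the range.

\begin{theorem}\label{thm:main}
There is an absolute constant $A$ such that, for all large $N$, every $0.4512$-deletion correcting code $C\subset\{0,1\}^N$ satisfies
\[
|C|\le 2^{(\log\log N)^A}.
\]
\end{theorem}

Equivalently, any larger set contains two strings with a common subsequence of length at least $0.5488N$.

Our second result covers the whole range, for all codewords except those with a long biased stretch. Call $w\in\{0,1\}^N$ \emph{$K$-balanced} if in every substring of $w$ the numbers of ones and zeros differ by at most $N/(\log N)^K$.

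\begin{theorem}\label{thm:balanced}
For every $p>\sqrt2-1$ there is a constant $K$ such that, for all large $N$, every $p$-deletion correcting code $C\subset\{0,1\}^N$ contains at most $(\log N)^K$ codewords that are $K$-balanced.
\end{theorem}

\runin{Sharpness.}
The codewords of~\cite{BGH} are concatenations of balanced blocks of bounded length, so Theorem~\ref{thm:balanced} fails for every $p<\sqrt2-1$. For $p<\frac12$, recall the code of Bukh and Ma~\cite{BM}. Fix a large integer $R$, and for each power $a\le\sqrt N$ of $R$ take the first $N$ bits of $0^a1^a0^a1^a\cdots$. These strings are $K$-balanced for large $N$. A common subsequence of the strings with parameters $a<a'$ splits into at most $N/a'+1$ constant pieces, and a piece of length $\ell$ spans at least $2\ell-a$ bits of the first string. Its length is therefore at most $N/2+N/(2R)+\sqrt N$. So the largest code of $K$-balanced strings carries $\Theta_p(N)$ bits for $p<\sqrt2-1$, and $\Theta_p(\log\log N)$ bits for $\sqrt2-1<p<\frac12$ and large $K$.

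\runin{Non-binary alphabets.}
As in~\cite{GHL}, one can group $q$-ary codewords by their two most frequent symbols and keep the first $\lceil 2N/q\rceil$ occurrences of these symbols. Theorem~\ref{thm:main} then bounds the size of a $q$-ary code correcting a $1-1.0976/q$ fraction of deletions by $q^2\,2^{(\log\log N)^A}$, for fixed $q$ and large $N$.

\runin{What we do not prove.}
The natural goal is the bound $O_p(\log N)$ for all codes and all $p>\sqrt2-1$. We fall short of it. In particular, for $\sqrt2-1<p<0.4512$ we bound only the number of balanced codewords. The constants $A$ and $K$ come from a compactness argument and are not explicit.

\subsection{Related works}

\noindent\textbf{Upper bounds.}
The proof in~\cite{GHL} cuts each codeword into polylogarithmically many blocks, records statistics of each block, and finds two codewords with the same record. According to~\cite{Hamai}, a preprint of Mergen~\cite{Mergen} gives a quasi-polynomial bound for $p>0.4887$. Hamai's theorem gives $|C|\le2^{o(N)}$ for $p\ge\sqrt2-1$. His proof, with its partition stopped at depth $O(\log\log N)$, appears to give a quasi-polynomial bound for each fixed $p>\sqrt2-1$, and we regard that as the bound to beat. Like~\cite{GHL}, it stores a scale for every block, which is the cost we avoid.

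\runin{Borrowed techniques.}
We use Hamai's idea of two bounded walks that read the strings from opposite ends. Lemma~\ref{lem:walk} is a continuous, dual form of his count of marked cells~\cite[Lemmas 2.2 and 3.1]{Hamai}, and the target stall fraction $\sqrt2-1$ is also his. Lemma~\ref{lem:reg} is the entropy regularity argument of~\cite{GHL} with Hamai's labels; regularity lemmas for strings go back to~\cite{APP}. Lemma~\ref{lem:basic} collects known facts on reflected walks and truncated variation (see~\cite{GL,Hamai}). We include proofs of all of these. The new ingredients are the one-sided form of Lemma~\ref{lem:match}, the paths of Section~\ref{sec:path} and the area argument of Section~\ref{sec:area}.

\section{Proof overview}

\noindent\textbf{Critical heights.}
Read a string with a walk that goes up on ones and down on zeros, and that stalls when it tries to leave $[-H,H]$. The fraction of stalls decreases as $H$ grows. Call $H$ critical if this fraction is about $\sqrt2-1$. Two strings of length $n$ that stall evenly at a common critical height have a common subsequence of length about $(2-\sqrt2)n$. There are only $O(\log n)$ essentially different heights. The difficulty is that the critical height can change from place to place, and recording it everywhere takes $\mathrm{poly}(\log n)$ bits.

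\runin{Letting one string lead.}
Suppose that $y$ is balanced. We cut $y$ into blocks and match each block, at its own critical height, against as much of $x$ as it needs. This requires no information about $x$, and it matches one pair of bits for every $2+\sqrt2$ bits used from the two strings. That is the efficiency we want. However, the matching may use up one string well before the other.

\runin{The area argument.}
To control this drift we record critical heights on a bounded number of long intervals, using $O(\log\log n)$ bits. If $x$ and $y$ have the same record, then matching $x_I$ with $y_J$ is the mirror image of matching $x_J$ with $y_I$. Suppose that the LCS were nevertheless short. From the LCS table we build a monotone function $\psi$ on the unit square. The mirror symmetry makes the Jacobian of $(s,t)\mapsto(\psi(s,t),\psi(t,s))$ nonpositive, while Green's formula shows that its integral over a triangle is positive.

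\runin{Imbalanced strings.}
A general string becomes balanced once we delete the bits at which it stalls at a height $N/\mathrm{poly}(\log N)$. If there are few such bits, we pay for deleting them. If there are many, then they already give a long common subsequence, and only the $O(\log\log N)$ largest heights are involved. We can afford to make this choice separately in $\mathrm{poly}(\log\log N)$ blocks. Balancing the two cases gives the constant $0.5488$.

\runin{Organization.}
Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:match} and~\ref{sec:reg} prove the matching and regularity lemmas, and Section~\ref{sec:path} combines them. Section~\ref{sec:area} contains the area argument. Section~\ref{sec:together} proves both theorems, and Section~\ref{sec:open} lists open questions.

\section{Preliminaries and Notation}\label{sec:prelim}

\noindent\textbf{Constants.}
Throughout,
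\[
\beta_*=\sqrt2-1,\qquad \theta=\frac{1+\beta_*}{2}=\frac1{\sqrt2},\qquad \lambda=1-\theta .
\]
Thus $2\lambda=2-\sqrt2$ and $\lambda\theta=\theta-\frac12$. The notation $O(\cdot)$ without a subscript hides absolute constants. Parameters called $\eps$ or $\eps_1$ are at most $1/100$.

\runin{Strings as functions.}
We view a string $w$ as a function $\sigma_w:[0,|w|]\to\{\pm1\}$ that is constant on unit intervals, with $+1$ for a one. The substring on an interval $I$ is $w_I$, and $S(w)=\int\sigma_w$ is the number of ones minus the number of zeros. Rounding the endpoints of $I$ changes $S$, $\LCS$ and the quantity $T_H$ below by $O(1)$. Our error terms always absorb this, so we omit such rounding.

\runin{Walks.}
For $H>0$, the \emph{walk of height $H$} on $w$ is the piecewise linear function $U:[0,|w|]\to[-H,H]$ with $U(0)=0$ and
\[
U'=\sigma_w\,(1-f_H),\qquad\text{where } f_H(s)=\mathbf 1[\,U(s)=H\sigma_w(s)\,].
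\]
We say that the walk \emph{stalls} where $f_H=1$. The \emph{truncated variation} of $w$ is
\[
T_H(w)=\max_c\Big\{\int c\,\sigma_w-2H\,j(c)\Big\},
\]
where $c$ ranges over $\pm1$-valued step functions and $j(c)$ counts sign changes. An optimal $c$ may be taken to change sign only at integers. Clearly $|S(w)|\le T_H(w)\le|w|$, and $T_H$ is unchanged by reversing $w$.

\begin{lemma}\label{lem:basic}
Let $0<H\le H'$.
\begin{enumerate}
\item[(a)] For every interval $I$, we have $\big|\int_I f_H-T_H(w_I)\big|\le 2H$.
\item[(b)] $f_{H'}\le f_H$.
\item[(c)] $T_H(w)\ge(1-2H)|w|$, and $0\le T_H(w)-T_{H'}(w)\le(H'/H-1)|w|$.
\item[(d)] If $|S(w_I)-\xi|I||\le2H$ for all intervals $I$, then $T_H(w)\le|\xi||w|+2H$.
\item[(e)] If $H$ is an integer, the stalls occupy whole bits. Deleting them leaves a string in which every substring has $|S|\le2H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $\int_Ic\sigma_w=\int_Ic\sigma_wf_H+\int_IcU'$. The first term is at most $\int_If_H$. Each of the $j(c)+1$ constant pieces of $c$ contributes at most $2H$ to the second term. Hence $T_H(w_I)\le\int_If_H+2H$.

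Conversely, let $c(s)$ be the value of $\sigma_w$ at the next stall in $I$, and keep $c$ constant after the last stall. The first term now equals $\int_If_H$. At each sign change, $U$ equals $H$ times the old value of $c$. So each inner piece contributes $2H$ to the second term, and if $j(c)\ge1$ the two outer pieces contribute nonnegative amounts. In all cases the second term is at least $2H(j(c)-1)$.

(b) The two walks satisfy $|U_{H'}-U_H|\le H'-H$. Indeed, while this holds, $U_{H'}=\pm H'$ forces $U_H=\pm H$. So the walks move differently only when $U_H$ alone stalls, and then their difference moves towards $\pm(H'-H)$ and cannot pass it. In particular, a stall at height $H'$ is a stall at height $H$.

(c) For the first claim take $c=\sigma_w$. For the second, an optimal $c$ for $H$ has $2Hj(c)\le|w|$, and we use this $c$ for $H'$.

(d) A constant piece $I$ of $c$ contributes at most $|\xi||I|+2H$ to $\int c\sigma_w$.

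(e) The walk takes integer values at integers. The value of $S$ on a substring of the remaining string is a difference of two values of $U$.
\end{proof}

\begin{definition}[Uniform strings]
A string $w$ is \emph{$(H,\Delta)$-uniform with parameters $(\beta,\xi)\in[0,1]\times[-1,1]$} if $\Delta\ge\max(H,1)$ and, for every interval $I$,
\[
\big|T_H(w_I)-\beta|I|\big|\le\Delta\qquad\text{and}\qquad\big|S(w_I)-\xi|I|\big|\le\Delta .
\]
\end{definition}

\runin{Critical heights.}
Given $\eps$ and $n$, let $\cH_{\eps,n}$ be the set of numbers $\eps(1+\eps)^i\le n$ with integer $i\ge0$. It has $O_\eps(\log n)$ elements. The \emph{critical height} $h(w)$ is the least $H\in\cH_{\eps,n}$ with $T_H(w)\le\beta_*|w|$, or $\infty$ if there is none. By Lemma~\ref{lem:basic}(c), it is not the least element of $\cH_{\eps,n}$. The same lemma therefore shows the following. If $T_{H_0}(w)\le\beta_*|w|$ for some $H_0\in[1,n/2]$, then
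\begin{equation}\label{eq:crit}
h(w)\le2H_0\qquad\text{and}\qquad(\beta_*-\eps)|w|\le T_{h(w)}(w)\le\beta_*|w| .
\end{equation}

\runin{The LCS table.}
For strings $u,v$ and integers $i,j$, put $L(i,j)=\LCS(u_{[0,i]},v_{[0,j]})$. We extend $L$ to the rectangle $[0,|u|]\times[0,|v|]$. In the unit cell with lower left corner $(i,j)$, let $d_1=L(i+1,j)-L(i,j)$ and $d_2=L(i,j+1)-L(i,j)$. Let $e=1$ if the two bits of the cell agree and $e=0$ otherwise. For $\alpha_1,\alpha_2\in[0,1]$ set
\[
L(i+\alpha_1,j+\alpha_2)=L(i,j)+\max\{d_1\alpha_1,\ d_2\alpha_2,\ e\min(\alpha_1,\alpha_2)\}.
\]
Since $d_1,d_2,e\in\{0,1\}$, this is linear on each edge of the cell, and it has the correct corner values by the LCS recursion. So $L$ is continuous and piecewise linear. Almost everywhere,
\begin{equation}\label{eq:table}
L_s,L_t\in\{0,1\}\qquad\text{and}\qquad L_s+L_t\ge\mathbf 1[\sigma_u(s)=\sigma_v(t)].
\end{equation}

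\runin{Paths and Green's formula.}
A \emph{forward path} in a rectangle is a continuous path that is nondecreasing in both coordinates and ends on the top or right side. A \emph{backward path} is nonincreasing in both coordinates and ends on the bottom or left side. We use Green's formula for Lipschitz functions $F,G$ on a polygon $R$:
\begin{equation}\label{eq:green}
\iint_R(F_sG_t-F_tG_s)=\oint_{\partial R}F\,dG .
\end{equation}

\section{The matching lemmas}\label{sec:match}

Fix strings $u,v$ with LCS table $L$, and a height $H$. Let $U(s)$ be the walk on $u$, with stall indicator $f(s)$. Let $V(t)$ be the walk on the reversal of $v$, with stall indicator $g(t)$, both written in terms of the position $t$ in $v$. Thus $V'=-\sigma_v(1-g)$, and $V=H\sigma_v$ at stalls. Put
\[
a(s)=\frac{1+f(s)}2,\qquad b(t)=\frac{1+g(t)}2 .
\]

\begin{lemma}[Walk inequality]\label{lem:walk}
Let $R\subset[0,|u|]\times[0,|v|]$ be a rectangle, or the part of a rectangle between two increasing piecewise linear curves. If $R$ has diameter $O(W)$, then
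\[
\iint_R(bL_s+aL_t)\ge\iint_R\Big(a+b-ab-\frac{1-\sigma_u\sigma_v}2\Big)-O(HW).
\]
\end{lemma}

\begin{proof}
Let $Z(s,t)=|U(s)+V(t)|$, and put $\hat a=a+Z_s/2$ and $\hat b=b-Z_t/2$. At almost every point where $f=0$ or $g=0$, the sum $U+V$ is nonzero; let $c$ be its sign. If $f=1$ then $\hat a=1$, and if $f=0$ then $\hat a=(1+c\sigma_u)/2$. Likewise $\hat b=1$ if $g=1$, and $\hat b=(1+c\sigma_v)/2$ if $g=0$. So $\hat a,\hat b\in\{0,1\}$, and~\eqref{eq:table} gives
\begin{equation}\label{eq:pointwise}
\hat bL_s+\hat aL_t\ge M:=\hat a\hat b\,\mathbf 1[\sigma_u=\sigma_v].
\end{equation}
We claim that almost everywhere
\begin{equation}\label{eq:marks}
M=a+b-ab-\frac{1-\sigma_u\sigma_v}2+\frac14\big[(1-g)Z_s-(1-f)Z_t+U'V'\big].
\end{equation}
If $f=g=0$, both sides equal $(1+c\sigma_u+c\sigma_v+\sigma_u\sigma_v)/4$. If $f=1$ or $g=1$, the bracket vanishes and $a+b-ab=1$, so the right side is $\mathbf 1[\sigma_u=\sigma_v]$. So is the left side. This is clear when $f=g=1$. When $f=1$ and $g=0$ we have $U=H\sigma_u$, so $c=\sigma_u$ and $\hat b=\mathbf 1[\sigma_u=\sigma_v]$. The remaining case is symmetric.

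Now integrate over $R$. Its horizontal and vertical sections are intervals, and $U,V,Z$ are $O(H)$. Each term in the bracket therefore contributes $O(HW)$, as we see by integrating first in $s$ or first in $t$. Finally,
\[
\hat bL_s+\hat aL_t=bL_s+aL_t+\tfrac12(Z_sL_t-Z_tL_s),
\]
and the last term contributes $O(HW)$ by~\eqref{eq:green}, since $R$ has perimeter $O(W)$.
\end{proof}

The next lemma asks for uniformity of only one of the two strings.

\begin{lemma}[One-sided matching lemma]\label{lem:match}
Let $v$ be a string of length $W$ that is $(H,\Delta)$-uniform with parameters $(\beta,\xi)$, where $\Delta\le W$. Put $b_0=(1+\beta)/2$. Let $u$ be any string with $\big||u|+T_H(u)-2b_0W\big|\le\Delta$. Then
\[
\LCS(u,v)\ge(1-b_0)W+\Big(1-\frac1{2b_0}\Big)|u|+\frac{\xi\,S(u)}{2b_0}-O(\sqrt{\Delta W}).
\]
\end{lemma}

\begin{proof}
Let $\rho=\sqrt{\Delta W}\ge\Delta$. We may assume that $\rho/W$ is less than a small absolute constant, since otherwise the claim is trivial. Put $\alpha(s)=\int_0^sa$. By Lemma~\ref{lem:basic}(a), $\alpha(|u|)=b_0W+O(\Delta)$. Apply Lemma~\ref{lem:walk} to the band
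\[
R=\{(s,t)\in[0,|u|]\times[0,W]:\ |\alpha(s)-b_0t|\le\rho\}.
\]
By uniformity and Lemma~\ref{lem:basic}(a), the integrals of $b-b_0$ and $\sigma_v-\xi$ over any interval are $O(\Delta)$. So we may replace $b$ by $b_0$ and $\sigma_v$ by $\xi$ at a cost of $O(\Delta W)$. For the term $bL_s$, this follows from~\eqref{eq:green} with $F=\int_0^t(b-b_0)$ and $G=L$. For the other terms, integrate first in $t$. We obtain
\[
\iint_R\big(b_0L_s+aL_t-m(s)\big)\ge-O(\Delta W),\qquad m=(1-b_0)a+b_0-\tfrac12+\tfrac12\xi\sigma_u .
\]
The band is the union of the curves $\Gamma_z=\{\alpha(s)-b_0t=z\}$ for $|z|\le\rho$. Along such a curve $ds=(b_0/a)\,dt$, and the area element is $dz\,dt/a$. The last inequality thus reads
\[
\int_{-\rho}^{\rho}\Big(\int_{\Gamma_z}dL-\int_{\Gamma_z}\frac ma\,dt\Big)dz\ge-O(\Delta W).
\]
The first inner integral is at most $\LCS(u,v)$. In the second,
\[
\frac ma\,dt=(1-b_0)\,dt+\Big(1-\frac1{2b_0}+\frac{\xi\sigma_u}{2b_0}\Big)ds .
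\]
Each $\Gamma_z$ starts within $O(\rho)$ of $(0,0)$ and ends within $O(\rho)$ of $(|u|,W)$. So the second inner integral equals the main term of the lemma up to $O(\rho)$. Dividing by $2\rho$ finishes the proof.
\end{proof}

\section{The entropy regularity argument}\label{sec:reg}

\begin{lemma}\label{lem:reg}
For every $\eps$ there is $c=c(\eps)$ with the following property. Let $w$ be a string and let $\cH$ be a set of $m\ge2$ heights. Then there is an integer $r\in[1/\eps,m^c]$ such that, when $w$ is cut into $r$ blocks of equal length $W$, all but $\eps r$ of the blocks are regular. Here a block $v$ is \emph{regular} if, for every interval $I$ and every $H\in\cH$,
\[
\Big|S(v_I)-\frac{|I|}{W}S(v)\Big|\le5\eps W\qquad\text{and}\qquad\Big|T_H(v_I)-\frac{|I|}{W}T_H(v)\Big|\le5\eps W+4H .
\]
\end{lemma}

\begin{proof}
Label each point $s$ by $\sigma_w(s)$ and by the number of $H\in\cH$ with $f_H(s)=1$. There are at most $2m+2$ labels, and by Lemma~\ref{lem:basic}(b) the label determines every $f_H(s)$.

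Let $q=\lceil1/\eps\rceil$. Cut $w$ into $q^d$ equal blocks, and let $e_d$ be the average entropy, in nats, of the label distribution of a block. Then $\ln(2m+2)\ge e_1\ge e_2\ge\dots\ge0$. Hence $e_d-e_{d+1}\le\eps^4/2$ for some $1\le d\le\lceil2\eps^{-4}\ln(2m+2)\rceil$. Take $r=q^d$.

For a block with label distribution $\mu$, let $\mu_1,\dots,\mu_q$ be the distributions of its $q$ sub-blocks. The difference $e_d-e_{d+1}$ is the average of $D_{\mathrm{KL}}(\mu_i\|\mu)$ over all blocks and all $i$. By Pinsker's and Jensen's inequalities, the average of $\|\mu_i-\mu\|_1$ is at most $\eps^2$. By Markov's inequality, all but $\eps r$ blocks satisfy $\frac1q\sum_i\|\mu_i-\mu\|_1\le\eps$.

Consider such a block and a function $\varphi$ of the label with $|\varphi|\le1$. The integral of $\varphi$ over an interval $I$ differs from $|I|$ times its block average by at most $5\eps W$. Indeed, the sub-blocks contained in $I$ contribute at most $\eps W$, and the two partial ones at most $2W/q$ each. Apply this to $\sigma_w$ and to $f_H$, and use Lemma~\ref{lem:basic}(a) for $I$ and for the whole block.
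\end{proof}

\section{Matching against a balanced string}\label{sec:path}

\begin{lemma}[Path lemma]\label{lem:path}
For every $\eps$ there is $K\ge1$ such that the following holds for large $n$. Let $u,v$ be strings of length at most $n$, with LCS table $L$. Suppose that every substring of $v$ has $|S|\le2H_0$, where $1\le H_0\le n/(\log n)^K$. Then there is a forward path from $(0,0)$ along which
\[
L(s,t)\ge\lambda(s+t)-O(\sqrt\eps\,n).
\]
\end{lemma}

\begin{proof}
If $|v|\le\eps n$, go straight up. Otherwise apply Lemma~\ref{lem:reg} to $v$ and $\cH_{\eps,n}$. The block length satisfies $n/(\log n)^{c'}\le W\le\eps n$ for some $c'=c'(\eps)$. Take $K=c'+1$, so that $2H_0\le\eps W$ for large $n$.

Let $v'$ be a regular block. By Lemma~\ref{lem:basic}(d), $T_{H_0}(v')\le2H_0\le\beta_*W$, so~\eqref{eq:crit} applies to $H=h(v')$. Also $|S(v')|\le\eps W$. Hence $v'$ is $(H,10\eps W)$-uniform with parameters $(\beta_*,0)$.

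We build the path from straight segments, taking the blocks of $v$ in order. Suppose that we have reached $(s,t)$, and that $v'$ is the next block. If fewer than $2W$ bits of $u$ remain, move to the right side and stop. Otherwise, if $v'$ is not regular, move to $(s,t+W)$.

If $v'$ is regular, let $H=h(v')$. By Lemma~\ref{lem:basic}(a), the function $\ell\mapsto\ell+T_H(u_{[s,s+\ell]})$ is within $2H$ of a continuous function that starts at $0$ and has slope between $1$ and $2$. So there is a substring $u'$ starting at $s$, of length at most $2W$, with $\big||u'|+T_H(u')-2\theta W\big|\le10\eps W$. Move to $(s+|u'|,t+W)$. Since $1-\theta=1-1/(2\theta)=\lambda$, Lemma~\ref{lem:match} gives
\[
\LCS(u',v')\ge\lambda(|u'|+W)-O(\sqrt\eps\,W).
\]

Concatenate these common subsequences. The irregular blocks have total length at most $\eps n$, so the claimed bound holds at every vertex of the path. Each segment has length $O(\eps n)$, so it holds along the whole path.
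\end{proof}

\section{The area argument}\label{sec:area}

This section makes no reference to strings. We write $E_1,E_2$ for the partial derivatives of $E$ in its first and second arguments.

\begin{lemma}[Area lemma]\label{lem:area}
Let $E:[0,1]^2\to\mathbb R$ be a Lipschitz function with the following properties.
\begin{enumerate}
\item[(P)] From every point $P$ there is a forward path on which $E\le E(P)$, and a backward path on which $E\ge E(P)$.
\item[(M)] For almost every $(s,t)$ there are $\kappa,\kappa'>0$ with
\[
\kappa E_1(s,t)+\kappa'E_2(s,t)\le0\qquad\text{and}\qquad\kappa'E_1(t,s)+\kappa E_2(t,s)\le0 .
\]
\end{enumerate}
Then $E(1,1)\le E(0,0)$.
\end{lemma}

\begin{proof}
Suppose that $E(0,0)=0$ and $E(1,1)=\eta>0$. Let $\gamma$ be a forward path from $(0,0)$ on which $E\le0$. The hypotheses are unchanged if we replace $E(s,t)$ by $E(t,s)$, so we may assume that $\gamma$ ends on the top side. Let $\Omega$ be the set of points that lie strictly to the right of all points of $\gamma$ at the same height. It is relatively open in the square, and its relative boundary lies on $\gamma$. It contains $(1,1)$ and no point of the left side.

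\medskip\noindent\emph{A monotone envelope.}
Let $\tilde E=\min(\eta,\max(E,0))$ on $\Omega$, and $\tilde E=0$ elsewhere. This function is Lipschitz, because $E\le0$ on $\gamma$. Define
\[
\psi(s,t)=\max_{s'\le s}\tilde E(s',t).
\]
Then $\psi$ is Lipschitz, takes values in $[0,\eta]$, and is nondecreasing in $s$.

It is also nonincreasing in $t$. To see this, let $t'<t$ and suppose that $\psi(s,t)=\tilde E(s',t)>0$ with $s'\le s$. On the backward path from $(s',t)$ given by (P) we have $E\ge E(s',t)>0$. This path avoids $\gamma$, so it stays in $\Omega$ and ends on the bottom side. It therefore contains a point $(s'',t')$ with $s''\le s$ and $\tilde E(s'',t')\ge\psi(s,t)$.

Since $\psi(1,1)=\eta$, we conclude that $\psi(0,t)=0$ and $\psi(1,t)=\eta$ for all $t$.

\medskip\noindent\emph{The sign of the Jacobian.}
Consider an interior point at which $\psi$ and $E$ are differentiable and $\psi_1>0$. There $\psi=\tilde E$, since otherwise $\psi$ would be locally constant in $s$. Also $0<\psi<\eta$, since $\psi_1$ vanishes at an extremum. So near this point $\psi\ge\tilde E=E$, with equality at the point itself. Hence $\nabla\psi=\nabla E$ there.

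We claim that almost everywhere
\begin{equation}\label{eq:jac}
\mathcal J(s,t):=\psi_1(s,t)\psi_1(t,s)-\psi_2(s,t)\psi_2(t,s)\le0 .
\end{equation}
The second product is nonnegative, so this is clear if $\psi_1(s,t)$ or $\psi_1(t,s)$ vanishes. If both are positive, then (M) gives $\kappa\psi_1(s,t)\le\kappa'|\psi_2(s,t)|$ and $\kappa'\psi_1(t,s)\le\kappa|\psi_2(t,s)|$. Multiplying these inequalities gives~\eqref{eq:jac}.

\medskip\noindent\emph{The integral of the Jacobian.}
Put $F(s,t)=\psi(s,t)$ and $G(s,t)=\psi(t,s)$, so that $\mathcal J=F_sG_t-F_tG_s$. Apply~\eqref{eq:green} to the triangle $0\le t\le s\le1$, traversed counterclockwise. On the bottom side, $G=0$. On the right side, $F=\eta$ and $G$ goes from $0$ to $\eta$. On the diagonal, $F=G$ goes from $\eta$ to $0$. Hence
\[
\iint_{0\le t\le s\le1}\mathcal J=0+\eta^2-\frac{\eta^2}2>0,
\]
which contradicts~\eqref{eq:jac}.
\end{proof}

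\section{Putting it all together}\label{sec:together}

\subsection{Statistics}

\begin{definition}[Statistics]
Let $\eps=1/k$ for an integer $k$, and let $w\in\{0,1\}^n$. A \emph{grid interval} is a nondegenerate subinterval of $[0,n]$ whose endpoints are multiples of $\eps n$. The \emph{$\eps$-statistics} of $w$ consist of:
\begin{enumerate}
\item the critical height $h(w_I)\in\cH_{\eps,n}\cup\{\infty\}$ for every grid interval $I$;
\item the integer $\lfloor T_{h(w_I)}(w_J)/(\eps n)\rfloor$ for all grid intervals $I,J$ with $h(w_I)<\infty$.
\end{enumerate}
\end{definition}

There are at most $k^2$ grid intervals. So, for large $n$, the number of possible $\eps$-statistics is at most
\begin{equation}\label{eq:count}
(|\cH_{\eps,n}|+1)^{k^2}(k+1)^{k^4}\le(\log n)^{k^2+1}.
\end{equation}

\subsection{The nearly balanced case}

\begin{proposition}\label{prop:core}
For every $\eta>0$ there are $\eps=1/k$ and $K\ge1$ such that the following holds for large $n$. Let $H_0\le n/(\log n)^K$ be a positive integer. Suppose that $x,y\in\{0,1\}^n$ have the same $\eps$-statistics, and that both are $(H_0,\eps n)$-uniform with parameters $(\beta,\xi)$, where $\beta\le2/5$. Then
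\[
\LCS(x,y)\ge(2\lambda-\lambda\beta-\eta)\,n .
\]
\end{proposition}

\begin{proof}
Suppose that the statement fails for some $\eta$. For each $k\ge100$, put $\eps=1/k$ and take $K$ from Lemma~\ref{lem:path}. Choose a counterexample $x,y$ whose length $n\ge k$ is large enough for that lemma, and let $L$ be its LCS table. We suppress the dependence of these objects on $k$.

Pass to a subsequence along which $\beta\to\beta_\infty$, $\xi\to\xi_\infty$, and the functions $L(ns,nt)/n$ converge uniformly to a Lipschitz function $\ell$ on $[0,1]^2$. Define
\[
E(s,t)=\lambda s+\lambda(1-\beta_\infty)t-\ell(s,t).
\]
Then $E(0,0)=0$ and $E(1,1)\ge\eta$. We obtain a contradiction by checking the hypotheses of Lemma~\ref{lem:area}.

\medskip\noindent\emph{Property (P).}
Delete from $y$ the stalls at height $H_0$, and call the result $y^\circ$. By Lemma~\ref{lem:basic}(e), every substring of $y^\circ$ has $|S|\le2H_0$. By uniformity and Lemma~\ref{lem:basic}(a), each $y_I$ contains $(1-\beta)|I|+O(\eps n)$ bits of $y^\circ$.

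Fix an integer point $(s_0,t_0)$. Apply Lemma~\ref{lem:path} to $x_{[s_0,n]}$ and the part of $y^\circ$ after position $t_0$. Inserting a vertical step for each deleted bit gives a forward path from $(s_0,t_0)$ in $[0,n]^2$. Along this path,
\begin{align*}
L(s,t)-L(s_0,t_0)&\ge\LCS(x_{[s_0,s]},y_{[t_0,t]})-O(1)\\
&\ge\lambda(s-s_0)+\lambda(1-\beta)(t-t_0)-O(\sqrt\eps\,n).
\end{align*}
Given $P\in[0,1]^2$, choose $(s_0,t_0)/n\to P$, rescale the paths, and parametrize them by $s+t$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a forward path from $P$ on which $E\le E(P)$.

For the backward path, apply Lemma~\ref{lem:path} to the reversals of $x_{[0,s_0]}$ and of the part of $y^\circ$ before $t_0$. Then use $L(s_0,t_0)-L(s,t)\ge\LCS(x_{[s,s_0]},y_{[t,t_0]})-O(1)$ in the same way.

\medskip\noindent\emph{Property (M).}
By Rademacher's theorem, for almost every interior point $(s,t)$ the function $\ell$ is differentiable at both $(s,t)$ and $(t,s)$. Fix such a point and a small $\delta>0$. Choose grid intervals $I,J$ such that $I/n\to[s,s+\delta]$ and $J/n\to[t,t+\delta]$ as $k\to\infty$.

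Since $\beta\le2/5<\beta_*$, uniformity shows that $T_{H_0}(x_I)$ and $T_{H_0}(y_I)$ are at most $\beta_*|I|$ for large $k$. So~\eqref{eq:crit} applies to the common critical height $H=h(x_I)=h(y_I)$, and $H\le2\eps n=o(n)$. Define $a$ and $b$ as in Section~\ref{sec:match}, for the strings $x,y$ and the height $H$. By Lemma~\ref{lem:basic}(a) and~\eqref{eq:crit}, the averages of $a$ and $b$ over $I$ both tend to $\theta$. By the second part of the statistics, their averages over $J$ tend, along a subsequence, to a common value $\kappa_\delta\in[\frac12,1]$. The averages of $\sigma_x$ and $\sigma_y$ over either interval tend to $\xi_\infty$.

Apply Lemma~\ref{lem:walk} to $I\times J$ and divide by $(\delta n)^2$. The right side tends to
\[
\theta+\kappa_\delta-\theta\kappa_\delta-\frac{1-\xi_\infty^2}2\ \ge\ \lambda(\kappa_\delta+\theta).
\]
For the left side, write $I=[s_1,s_2]$. Then
\[
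\iint_{I\times J}bL_s=\int_Jb(t')\big(L(s_2,t')-L(s_1,t')\big)\,dt'.
\]
Differentiability at $(s,t)$ gives $\ell(s+\delta,t')-\ell(s,t')=\delta\ell_1(s,t)+o(\delta)$, uniformly for $t'\in[t,t+\delta]$. The term $aL_t$ is treated in the same way. Letting $k\to\infty$, we obtain
\[
\kappa_\delta\,\ell_1(s,t)+\theta\,\ell_2(s,t)\ge\lambda(\kappa_\delta+\theta)-o_\delta(1),
\]
where $o_\delta(1)\to0$ as $\delta\to0$. The same argument for the rectangle $J\times I$, with the same height $H$, gives
\[
\theta\,\ell_1(t,s)+\kappa_\delta\,\ell_2(t,s)\ge\lambda(\kappa_\delta+\theta)-o_\delta(1).
\]
Let $\delta\to0$ along a sequence for which $\kappa_\delta\to\kappa\in[\frac12,1]$. Since $E_1=\lambda-\ell_1$ and $E_2\le\lambda-\ell_2$, property (M) holds with this $\kappa$ and with $\kappa'=\theta$.
\end{proof}

\subsection{Finishing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
Apply Proposition~\ref{prop:core} with $\eta=p-(\sqrt2-1)$, and increase $K$ so that $K\ge k^2+1$. Put $H_0=\lceil N/(2(\log N)^K)\rceil$. By Lemma~\ref{lem:basic}(d), every $K$-balanced string is $(H_0,\eps N)$-uniform with parameters $(0,0)$ when $N$ is large. Two such strings with the same $\eps$-statistics have a common subsequence of length at least $(2\lambda-\eta)N=(1-p)N$. So distinct $K$-balanced codewords have distinct statistics, and~\eqref{eq:count} gives the bound.
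\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\eps$ and $K$ from Proposition~\ref{prop:core} for $\eta=10^{-5}$, and let $\eps_1\le10^{-5}$ be a constant that is sufficiently small in terms of $\eps$. Put $H_0=\lfloor N/(\log N)^{K+1}\rfloor$. Let $\mathcal G$ be the set of heights $H_0(3/2)^i\le N$ with integer $i\ge0$, so that $|\mathcal G|=O_K(\log\log N)$.

For each $w\in\{0,1\}^N$, apply Lemma~\ref{lem:reg} with $\eps_1$ and $\mathcal G$. This cuts $w$ into $r\le(\log\log N)^{c'}$ blocks of length $n=N/r$, for a constant $c'$. For large $N$ we have $r\le\log N$, so $H_0\le n/(\log n)^K$ and $H_0\le\eps_1n$. The \emph{record} of $w$ consists of $r$ and the following data for each block $v$:
\begin{itemize}
\item whether $v$ is regular;
\item the integer $\lfloor S(v)/(\eps_1n)\rfloor$, and the integers $\lfloor T_H(v)/(\eps_1n)\rfloor$ for $H\in\mathcal G$;
\item the $\eps$-statistics of $v$.
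\end{itemize}
By~\eqref{eq:count}, the data for one block take at most a constant times $\log\log N$ bits. So there are at most $2^{(\log\log N)^A}$ records, for an absolute constant $A$. It suffices to show that two strings $x,y$ with the same record have $\LCS(x,y)\ge0.5488N$.

Let $u$ and $v$ be corresponding regular blocks of $x$ and $y$. Put $\xi=S(v)/n$ and $\beta_H=T_H(v)/n$. Call $H\in\mathcal G$ \emph{admissible} if $H\le4\eps_1n$; in particular, $H_0$ is admissible. For admissible $H$, both $u$ and $v$ are $(H,22\eps_1n)$-uniform with parameters $(\beta_H,\xi)$. We show that $\LCS(u,v)\ge0.54887n$.

\smallskip
\textbf{Case 1.} $\beta_{H_0}\le0.126$.
Since $22\eps_1\le\eps$, Proposition~\ref{prop:core} applies and gives
\[
\LCS(u,v)\ge(2\lambda-0.126\lambda-10^{-5})\,n\ge0.54887n .
\]

\smallskip
\textbf{Case 2.} $0.126\le\beta_H\le0.7$ for some admissible $H$.
Apply Lemma~\ref{lem:match} with $b_0=(1+\beta_H)/2\in[0.563,0.85]$. Since $\xi S(u)\ge\xi^2n-\eps_1n\ge-\eps_1n$, we get
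\[
\LCS(u,v)\ge\Big(2-b_0-\frac1{2b_0}-O(\sqrt{\eps_1})\Big)n .
\]
The function $2-b_0-1/(2b_0)$ is concave, and it exceeds $0.5489$ at both $0.563$ and $0.85$. This suffices when $\eps_1$ is small.

\smallskip
\textbf{Case 3.} Neither of the previous cases applies.
Then $\beta_{H_0}>0.7$. By Lemma~\ref{lem:basic}(c), consecutive values of $\beta_H$ differ by at most $\frac12$, so they cannot jump over the interval $[0.126,0.7]$. Hence $\beta_H>0.7$ for the largest admissible $H$, which satisfies $2H\ge5\eps_1n$. Regularity of $v$ and Lemma~\ref{lem:basic}(d) now give $|\xi|\ge0.7-8\eps_1$. So the same bit occurs at least $0.84n$ times in each of $u$ and $v$, and $\LCS(u,v)\ge0.84n$.

\smallskip
Concatenating over the regular blocks gives $\LCS(x,y)\ge(1-\eps_1)\cdot0.54887N-O(r)\ge0.5488N$.
\end{proof}

\section{Conclusion and open questions}\label{sec:open}

For balanced strings, knowing the critical heights on a bounded number of intervals is enough to reach the optimal constant $2-\sqrt2$. For general strings we lose in both the constant and the size of the record. Three questions remain.

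\begin{enumerate}
\item Does Theorem~\ref{thm:main} hold for every $p>\sqrt2-1$? The loss comes from the term $\xi S(u)$ in Lemma~\ref{lem:match}. It is negative when a biased block meets a block with the opposite bias. We remove it by deleting bits from one string, which costs $\lambda\beta$ in Proposition~\ref{prop:core}.

\item Is $|C|=O_p(\log N)$ throughout $\sqrt2-1<p<\frac12$? This would extend the conjecture of~\cite{GHL} to the full range. Even for balanced codes, we do not know whether the exponent in Theorem~\ref{thm:balanced} can be made independent of $p$.

\item How large can a code be at exactly $p=\sqrt2-1$? Our arguments need a fixed gap above the threshold, so they do not improve Hamai's bound at that point.
\end{enumerate}

\begin{thebibliography}{9}

\bibitem{APP} M.~Axenovich, Y.~Person and S.~Puzynina. A regularity lemma and twins in words. \emph{J. Combin. Theory Ser. A} 120 (2013), 733--743.

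\bibitem{BGH} B.~Bukh, V.~Guruswami and J.~H\aa stad. An improved bound on the fraction of correctable deletions. \emph{IEEE Trans. Inform. Theory} 63 (2017), 93--103.

\bibitem{BM} B.~Bukh and J.~Ma. Longest common subsequences in sets of words. \emph{SIAM J. Discrete Math.} 28 (2014), 2042--2049.

\bibitem{GL} R.~Ghomrasni and R.~\L ochowski. The play operator, the truncated variation and the generalisation of the Jordan decomposition. arXiv:1311.6405, 2013.

\bibitem{GHL} V.~Guruswami, X.~He and R.~Li. The zero-rate threshold for adversarial bit-deletions is less than $1/2$. \emph{IEEE Trans. Inform. Theory} 69 (2023), 2218--2239. arXiv:2106.05250.

\bibitem{Hamai} R.~Hamai. The zero-rate threshold for adversarial binary deletions. arXiv:2612.22047, 2026.

\bibitem{Mergen} G.~Mergen. Improved zero-rate thresholds for adversarial deletions under unique and fixed-list decoding. Preprint, December 2026, as reported in~\cite{Hamai}.

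\end{thebibliography}
\end{document}
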